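\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\At}{\mathbb A}
\newcommand{\Tt}{\mathbb T}
\newcommand{\h}{\hbar}
\newcommand{\te}{\vartheta}
\newcommand{\Ab}{\mathcal A}
\newcommand{\Zb}{\mathcal Z}
\newcommand{\DD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\Base}{\mathscr B}
\newcommand{\Xt}{\widetilde X}
\newcommand{\Wt}{\widetilde W}
\newcommand{\One}{\mathbf 1}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Att}{Att}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
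\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Stable envelopes on affine bow varieties]{Shuffle formula and 3d mirror symmetry for\\ stable envelopes on affine bow varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an explicit formula for the elliptic stable envelopes of every Cherkis bow variety of affine type A, in every chamber. It is one symmetrized product of theta functions, read off from the tie diagram, and it contains the finite type formula of Botta and Rim\'anyi. We deduce the conjectured 3d mirror symmetry of elliptic stable envelopes in affine type A, and the existence of the duality interface. In particular, the elliptic stable envelope of the Hilbert scheme of points in the plane is self-dual.
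\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a holomorphic symplectic variety with a torus action. Under suitable hypotheses, Aganagic and Okounkov \cite{AO,O} attach to each fixed point $f$ an elliptic cohomology class $\Stab(f)$, its {\em elliptic stable envelope}. This class depends on equivariant variables $a$, K\"ahler variables $z$, and the weight $\h$ of the symplectic form.

According to 3d mirror symmetry, such varieties come in pairs $X,X^!$ with matching fixed points, and
\begin{equation}\label{eq:intro}
\frac{\Stab(f)|_g}{\Stab(g)|_g}=\pm\frac{\Stab(g^!)|_{f^!}}{\Stab(f^!)|_{f^!}}
\end{equation}
once $a$ and $z$ are exchanged and $\h$ is inverted. In its strong form the prediction asks for a single class on $X\times X^!$, the {\em duality interface}, which restricts to the stable envelopes of both factors \cite[Def.~1]{KS}.

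For bow varieties of {\em finite} type A, whose brane diagrams lie on a line, Botta and Rim\'anyi proved \eqref{eq:intro} in \cite{BR1}. In \cite{BR2} they expressed $\Stab(f)$ as a shuffle product of simple functions, one for each tie of $f$. Our subject is {\em affine} type A, where the diagram lies on a circle. This class contains $\Hilb^d(\C^2)$, the instanton moduli spaces, and all quiver varieties of cyclic quivers. The identity \eqref{eq:intro} for this class is stated as a conjecture by Lyu and Rim\'anyi \cite{LR}, who prove the $\h=0$ part of its consequence for quadratic forms. (They also point to work of Botta and Rim\'anyi on the affine case, which we have not seen.) For the Hilbert scheme, see \cite[Conj.~1]{S2}.

Our main result, Theorem~\ref{thm:main}, extends the formula of \cite{BR2} to all bow varieties of affine type A and all chambers. We use it to prove \eqref{eq:intro} for all of these varieties (Theorem~\ref{thm:mirror}) and to construct the duality interface (Theorem~\ref{thm:interface}). Corollary~\ref{cor:hilb} is the case of the Hilbert scheme. As in finite type, the mirror statements are for the standard stability condition and the standard chambers. We do not treat the mirror symmetry of vertex functions, which is known in finite type \cite{BD}.

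For the affine bow varieties that are quiver varieties, elliptic formulas were found by Smirnov \cite{S1}, Botta \cite{B} and Dinkins \cite{D}; see also \cite{COZZ} for cohomology and K-theory. Those elliptic formulas involve sums over trees in Young diagrams. Ours has more variables, but no sum other than the symmetrization.

Here is the idea. We move the D5 branes around the circle until all ties point the same way. A neighborhood of the fixed points of $X$ then embeds in the cotangent bundle of a Quot scheme, where a log resolution produces an explicit class. The embedding is the circular version of the D5 resolution of \cite{BR1}. The new difficulty is that its normal bundle is not trivial, so we have to divide by a nonconstant Euler class. We do this by controlling supports. For \eqref{eq:intro} we follow \cite{BR1} in reducing to branes of charge one. There the affine symmetric group takes the place of the symmetric group, and we adapt the two recursions of Rim\'anyi and Weber \cite{RW1,RW2}; cf.\ \cite{RSVZ,LZZ}. The treatment of level-rank duality through affine category $\mathcal O$ in \cite{SVV} suggested this route.

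After setting up the geometry in \S\S\ref{sec:bow}--\ref{sec:stab}, we state the formula in \S\ref{sec:formula} and prove it in \S\ref{sec:proof}. Mirror symmetry is the subject of \S\ref{sec:mirror}.

\section{Bow varieties of affine type A}\label{sec:bow}

\subsection{Separated brane diagrams}

A brane diagram $\DD$ is a circle with $m\ge1$ NS5 branes, $n\ge1$ D5 branes, and a vector space of prescribed dimension on each arc. We recall the bow variety $X=X(\DD)$ of \cite{NT}. An NS5 brane carries a leftward map $C$ and a rightward map $D$. A D5 brane, with spaces $\xi$ on its left and $\xi'$ on its right, carries
\[
A:\xi'\to\xi,\quad B\in\End\xi,\quad B'\in\End\xi',\quad \mathsf a:\C\to\xi,\quad \mathsf b:\xi'\to\C
\]
with $BA-AB'+\mathsf{ab}=0$, subject to two conditions:
\begin{itemize}
\item[(S1)] no nonzero $B'$-invariant subspace lies in $\ker A\cap\ker\mathsf b$;
\item[(S2)] no proper $B$-invariant subspace contains $\im A+\im\mathsf a$.
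\end{itemize}
Each end of an arc supplies an endomorphism ($B$, $B'$, $CD$ or $DC$), and the two must agree. The variety $X$ is the GIT quotient by the general linear groups of the arcs, for the determinant character. It is smooth and symplectic.

We work on the universal cover, where the D5 branes $\Ab_j$ and the NS5 branes $\Zb_k$ are indexed by $\Z$. The torus $\Tt=\At\times\C^\times_\h$ acts on $X$, and we assume that it has a fixed point. The coordinates on $\At$ are the weights $a_1,\dots,a_n$ of the lines at the D5 branes, and the character $t$ by which all weights are multiplied when we move one period to the right. Thus $a_{j+n}=ta_j$. The maps $D,B,B',\mathsf b$ have weight $\h$. (In \cite{BR2} this weight is put on $C$ instead of $D$, which only rescales the tautological bundles.)

A Hanany--Witten transition moves $\Ab_j$ to the right across an NS5 brane. It induces a $\Tt$-equivariant isomorphism of bow varieties. If $\xi_1,\xi_2,\xi_3$ are the three tautological bundles involved, then in K-theory it replaces
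\begin{equation}\label{eq:HW}
\xi_2\quad\text{by}\quad \xi_3+\h^{-1}(\xi_1-\xi_2)+a_j;
\end{equation}
see \cite[\S7]{NT}, \cite{RS}, \cite[\S2]{LR}. So we may assume that $\DD$ is {\em separated}:
\[
\cdots\ \Ab_0\ \ \Zb_m\cdots\Zb_2\,\Zb_1\ \ \Ab_1\,\Ab_2\cdots\Ab_n\ \ \Zb_0\cdots\Zb_{1-m}\ \ \Ab_{n+1}\ \cdots
\]
Let $V_k$ and $V'_k$ be the bundles immediately to the left and to the right of $\Zb_k$. Then $V_{k-m}=tV_k$, and $V'_k=V_{k-1}$ for $1<k\le m$. Put $r_k=\dim V'_k-\dim V_k$, and let $c_j$ be the dimension on the left of $\Ab_j$ minus the dimension on its right. Set $N=\sum_{j=1}^nc_j=\sum_{k=1}^mr_k$.

To {\em wind} $\DD$ is to move every D5 brane to the right across $m$ NS5 branes. This adds $m$ to each $c_j$. From now on we assume that all $c_j\ge1$.

\subsection{Embedding in a quiver variety}

Consider a D5 brane with $c=\dim\xi-\dim\xi'\ge1$. Since $B(\im A)\subset\im A+\C\mathsf a$, condition (S2) says that an initial segment of $\mathsf a,B\mathsf a,\dots$ is a basis of $\xi/\im A$. In particular $\mathsf a\notin\im A$. So $\ker A$ is $B'$-invariant and killed by $\mathsf b$, and (S1) says that $A$ is injective. Hence $\xi=\langle\mathsf a,\dots,B^{c-1}\mathsf a\rangle\oplus\xi'$, and all the data can be read from the matrix of $B$. This is the normal form of \cite[\S3]{NT}; cf.\ \cite{J}.

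Applying it to $\Ab_1,\dots,\Ab_n$ we obtain
\[
V'_1=F\oplus F_\infty,\qquad F=F_1\oplus\dots\oplus F_n,\qquad F_\infty=V_0,
\]
where $F_j$ has a basis $e_{j,0},\dots,e_{j,c_j-1}$ of weights $u_{j,i}=a_j\h^{-i}$. The data at the D5 branes amount to one endomorphism $B$ in the affine subspace $S\subset\End V'_1$ defined as follows. Its blocks $B_{j'j}:F_j\to F_{j'}$ satisfy:
\begin{itemize}
\item $B_{jj}e_{j,i}=e_{j,i+1}$ and $B_{j'j}e_{j,i}=0$, for $j\le n$, $i<c_j-1$ and $j<j'\le\infty$;
\item $\im B_{jj'}\subset\C e_{j,0}$ for $j<j'\le\infty$.
\end{itemize}
The remaining equations are
\begin{equation}\label{eq:moment}
D_1C_1=B,\qquad D_{k+1}C_{k+1}=C_kD_k\quad(0<k<m),\qquad B_{\infty\infty}=C_mD_m.
\end{equation}
We choose the sign of the stability character so that a solution is stable when $F$ generates all $V_k$ under the maps $C,D$.

If we drop the condition $B\in S$, we get the Nakajima variety $\Xt$ of the cyclic quiver with spaces $V_1,\dots,V_m$ and framing $F$. Let $S^0$ be the vector space parallel to $S$, and let $F'_j=F_j/\C e_{j,0}$ and $F'=\bigoplus F'_j$. Then $X\subset\Xt$ is the zero locus of a $\Tt$-invariant section $\mathsf s$ of
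\begin{gather*}
\cN=\h\End V'_1/S^0=\cN_+\oplus\cN_-\oplus\cN_0,\qquad
\cN_+=\h\Hom(V_0,F'),\qquad \cN_-=\Hom(F',V_0),\\
\cN_0=\bigoplus_{1\le j<j'\le n}\h\Hom(F_{j'},F'_j)\ \oplus\bigoplus_{1\le j\le j'\le n}\Hom(F'_j,F_{j'}).
\end{gather*}

\begin{lemma}\label{lem:transv}
The section $\mathsf s$ is transverse to the zero section.
\end{lemma}

\begin{proof}
We show that the equations \eqref{eq:moment}, in the unknowns $C,D$ and $B\in S$, have surjective differential at a stable solution. A covector annihilating the image is a tuple $\eta_0\in\End V'_1$, $\eta_k\in\End V_k$ that commutes with all $C_k,D_k$, and for which $\eta=\eta_0-(0\oplus\eta_m)$ is trace-orthogonal to $S^0$. We have $[B,\eta_0]=0$ and $[B,0\oplus\eta_m]\in S^0$, so $[B,\eta]\in S^0$.

We claim that $\eta\perp S^0$ and $[B,\eta]\in S^0$ force $\eta=0$. Write $e_i=e_{1,i}$ and $c=c_1$. Orthogonality gives $e^*_{c-1}\eta=0$ and $\eta e_0\in F_1$. Since $[B,\eta]e_i=0$ for $i<c-1$, we have $\eta e_i=B^i\eta e_0$. If $\eta e_0\ne0$, one of these vectors has a nonzero $e_{c-1}$-coordinate. Hence $\eta F_1=0$. For $i\ge1$ the covector $e_i^*[B,\eta]$ vanishes on the other blocks, and $e_i^*B\in e^*_{i-1}+\C e^*_{c-1}$. So $e_i^*\eta=0$ implies $e_{i-1}^*\eta=0$. Thus the rows and columns of $\eta$ belonging to $F_1$ vanish. Delete $F_1$ and repeat. In the end only $\eta_{\infty\infty}$ remains, and it vanishes by orthogonality.

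It follows that $\eta_0F=0$. By stability all $\eta_k$ vanish.
\end{proof}

Let $\cQ$ be the smooth moduli space of tuples $(C_k)$ for which $F$ generates all $V_k$. It is a Quot scheme of an orbifold affine line. Its cotangent bundle $T^*\cQ$ is open in $\Xt$, and
\[
T\cQ=\sum_{k=1}^m\bigl(\Hom(V'_k,V_k)-\End V_k\bigr).
\]
Both $\cQ$ and $\Xt$ carry an action of a larger torus $\widetilde\Tt$, for which the $u_{j,i}$ $(1\le j\le n)$ are independent characters.

\subsection{Torus fixed points}

By stability, every $\At$-weight of $V_k$ at an $\At$-fixed point is some $a_j$, $j\in\Z$. We call $\DD$ {\em wound} if at all points of $X^\At$ the bundles $V_1,\dots,V_m$ only have weights $a_j$ with $j\ge1$. By \eqref{eq:HW}, winding acts on $\At$-characters by
\begin{equation}\label{eq:wind}
V_k\longmapsto tV_k+\sum_{j=1}^n(c_j+m-k)\,a_j\qquad(1\le k\le m).
\end{equation}
Hence every diagram becomes wound after finitely many windings, and then stays wound. We call it {\em $K$-wound} after $K\ge0$ further windings. From now on $\DD$ is wound.

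A {\em tie} $\One_{kj}$ joins $\Ab_j$ to a brane $\Zb_k$ on its left. A {\em tie diagram} is a set of ties that is invariant under the translation $\One_{kj}\mapsto\One_{k-m,j+n}$ and covers each arc as many times as its dimension. We label its ties by
\[
\cP=\{(j,i): j\in\Z,\ 0\le i<c_j\},
\]
where $i$ counts the ties at $\Ab_j$ from longest to shortest. For $p=(j,i)$, let $\Zb_{o(p)}$ be the first NS5 brane to the left of $\Ab_j$, and let $\Zb_{f(p)}$ be the end of the tie $p$. We identify the tie diagram with the function $f:\cP\to\Z$, and we set
\[
P_k(f)=\{p: o(p)\le k<f(p)\},\qquad P'_k(f)=\{p:o(p)\le k\le f(p)\}.
\]
The following is a case of the known description of the fixed points \cite{N,GR}. We include the proof because we need the linear maps.

\begin{lemma}\label{lem:fixed}
The points of $X^\At$ correspond to tie diagrams, and they lie in $T^*\cQ$. We have $V_k|_f=\sum_{p\in P_k(f)}u_p$. If $\DD$ is $K$-wound, then $a_j$ has multiplicity $c_j-k$ in $V_k|_f$ for $1\le j\le n$ and $1\le k\le mK$.
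\end{lemma}

\begin{proof}
Fix $1\le j\le n$. The part of weight $a_j$ of a fixed point is a chain $F_j\rightleftarrows V_1^{(j)}\rightleftarrows V_2^{(j)}\rightleftarrows\cdots$. Write $C^k=C_k\cdots C_1$. By \eqref{eq:moment},
\begin{equation}\label{eq:DC}
D_kC^k=C^{k-1}B_{jj}.
\end{equation}
So stability means that all $C^k$ are onto. The chain is therefore determined by $B_{jj}$ and the flag of kernels of the $C^k$, subject to $B_{jj}\ker C^k\subset\ker C^{k-1}$. In particular the companion matrix $B_{jj}$ is nilpotent, so it is a Jordan block. Each kernel is then spanned by a final segment of the basis, and its dimension jumps by at most one at each step. The $c_j$ places of the jumps are the ends of the ties at $\Ab_j$. Conversely, every choice of ends with the right total dimensions gives a fixed point. The last assertion follows from \eqref{eq:wind}.
\end{proof}

\section{Stable envelopes}\label{sec:stab}

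\subsection{Elliptic cohomology classes}

Let $\te(x)=(x^{1/2}-x^{-1/2})\prod_{i>0}(1-q^ix)(1-q^i/x)$. We attach a K\"ahler variable $z_k$ to $\Zb_k$, with $z_{k+m}=\tau z_k$. Let $\Base$ be the product of copies of $\C^\times/q^\Z$ with coordinates $a_1,\dots,a_n,t,z_1,\dots,z_m,\tau,\h$. A {\em class} on a $\Tt$-variety is a section of a line bundle on its elliptic cohomology scheme over $\Base$. We call a line bundle or a K-theory class {\em constant} if it is pulled back from a point.

For a virtual bundle $\xi=\sum\pm x$, the Euler class $\te(\xi)=\prod\te(x)^{\pm1}$ is a meromorphic section of the Thom sheaf $\Theta(\xi)$. In additive notation, $\Theta(\xi)$ has the {\em quadratic form} $\sum\pm x^2$. The line bundle $\cU(V,\kappa)=\Theta((V-\dim V)(\kappa-1))$ has the form $2\kappa\,c_1(V)$. Line bundles built in this way from Chern roots and parameters are determined by their forms.

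We use pullback, proper pushforward, localization, and the following standard facts about supports \cite{G,AO,O}. The Euler class of a bundle with an invariant section is supported on the zero locus. Classes with closed support $\Lambda$ only depend on a neighborhood of $\Lambda$. If $\Lambda\subset Y\subset U$, with $Y$ smooth and closed in the smooth variety $U$, then pushforward identifies classes on $Y$ supported on $\Lambda$ with classes on $U$ supported on $\Lambda$. This Thom isomorphism twists the line bundle by the Thom sheaf of the normal bundle.

\subsection{Attracting sets}

Let $\nu$ be a cocharacter of $\At$, and let $\deg$ denote the pairing with $\nu$. We call $\nu$ {\em generic} if the numbers $\deg a_j$, $j\in\Z$, are distinct. Every chamber contains a generic cocharacter, and we fix one. Since only the degrees $\deg a_j$ occur in $V_k$ at a $\nu$-fixed point, we have $\Xt^\nu=\Xt^\At$. A superscript $-$ denotes the part of negative degree of a representation. Let $\epsilon=\pm$ be the sign of $\deg t$.

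We say that $\DD$ is {\em adapted} to $\nu$ if it is $K$-wound for some $K$ with
\[
(K+1)\,|\deg t|>\deg a_j-\deg a_{j'}\qquad(1\le j,j'\le n).
\]
This can always be achieved by winding, and we assume it. The {\em standard chambers} $\mathfrak C_+$ and $\mathfrak C_-$ are those in which $\deg a_j$ increases, respectively decreases, with $j\in\Z$. For them $K=0$ suffices.

Let $\Att(g)\subset X$ be the attracting cell of a fixed point $g$. Write $g<f$ if $\bigotimes_{k=1}^m\det V_k$ has smaller degree at $g$ than at $f$. Put $X_{\le f}=\Att(f)\cup\bigcup_{g<f}\Att(g)$.

We say that a point of $\Xt$ is {\em bounded by $f$} if the $V_k$ have periodic decreasing filtrations $V_k^{\ge\delta}$, with the same graded dimensions as $V_k|_f$, which are preserved by all $C_k,D_k$. Here $F$ is filtered by degree. At any point of $\Xt$, let $\cG^{\ge\delta}V_k$ be the span of the images in $V_k$ of the spaces $F_j$ with $j\in\Z$ and $\deg a_j\ge\delta$, along all paths through the spaces $V_i$.

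\begin{lemma}\label{lem:bounded}
If $y\in\Xt$ is bounded by $f$, then $y_0=\lim_{s\to0}\nu(s)y$ exists. The graded space $V_k|_{y_0}$ is the associated graded of the filtration $\cG^{\ge\delta}V_k\subset V_k^{\ge\delta}$. If $y\in X$, then $y\in X_{\le f}$. The set $X_{\le f}$ is closed.
\end{lemma}

\begin{proof}
The inclusion $\cG^{\ge\delta}V_k\subset V_k^{\ge\delta}$ is clear. It shows that $\cG$ vanishes for large $\delta$, and that $\cG$ is also respected by the map $V_1\to F$. By stability $\cG$ is exhaustive. Its associated graded is generated by $F$, so it is stable, and it is the limit. If $y\in X$, then either the inclusions are equalities and $y_0=f$, or $y_0<f$. Finally, the set of points of $X$ bounded by $g$ contains $\Att(g)$, and it is closed because flag varieties are projective.
\end{proof}

\subsection{Elliptic stable envelopes for affine bow varieties}\label{sec:defstab}

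Put $\alpha=T\cQ-\cN_-$. Then $TX=\alpha+\h\alpha^\vee-\cN_0$, so $\alpha$ is a polarization up to a constant. Define
\[
\tilde\kappa_k=\h^{-r_{k+1}}\frac{z_{k+1}}{z_k}\cdot
\begin{cases}\h^N& k=m,\ \epsilon=-,\\ 1&\text{otherwise,}\end{cases}
\qquad
\kappa_k=\tilde\kappa_k\cdot
\begin{cases}\h^{N-n}& k=m,\ \epsilon=+,\\ 1&\text{otherwise,}\end{cases}
\]
and
\[
\widetilde\cL=\Theta(T\cQ)\otimes\bigotimes_{k=1}^m\cU(V_k,\tilde\kappa_k),\qquad
\cL=\Theta(\alpha)\otimes\bigotimes_{k=1}^m\cU(V_k,\kappa_k).
\]
Since $\dim F'=N-n$, a comparison of quadratic forms gives
\begin{equation}\label{eq:LL}
\cL\cong\widetilde\cL\otimes\Theta(-\cN_\epsilon)\quad\text{up to a constant line bundle.}
\end{equation}

Let $\cH$ be the sheaf on $\Base$ of $\cL$-valued classes on $X$ supported on $\bigcup_g\Att(g)$. This set is paved by affine spaces. So $\cH$ is a vector bundle, filtered by the line bundles $\cL_g=\cL|_g\otimes\Theta(-T^-_gX)$. Restriction to the fixed points is triangular on $\cH$, with diagonal entries $\te(T^-_gX)$. In particular it is injective.

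\begin{definition}\label{def:stab}
The stable envelope $\Stab(f)$ is a meromorphic section of $\cH\otimes\cL_f^{-1}$ which is supported on $X_{\le f}$, satisfies $\Stab(f)|_f=\te(T_f^-X)$, and has poles only along divisors pulled back from the variables $z,\tau,\h$.
\end{definition}

\begin{lemma}[cf.\ \cite{AO,O}]\label{lem:unique}
Such a section is unique, and it has no pole along a divisor $\h=\mathrm{const}$.
\end{lemma}

\begin{proof}
Fix any value of $\h$ and generic values of $z,\tau$. On the remaining abelian variety, $\cL_g\otimes\cL_f^{-1}$ has degree zero because $\alpha$ is a polarization. For $g<f$ it is nontrivial, because some $\det V_k$ has different $\At$-weights at $f$ and $g$. So it has no nonzero sections. Both the difference of two envelopes and the leading coefficient of a pole along $\h=\mathrm{const}$ are sections of a bundle filtered by these line bundles.
\end{proof}

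The envelope of \cite{AO,O} for the line bundle $\cL$ satisfies Definition~\ref{def:stab}, so the two notions agree.

\section{Shuffle formula for stable envelopes of affine bow varieties}\label{sec:formula}

\subsection{The \texorpdfstring{$\Wt$}{W-tilde} function}

Order $\cP$ by declaring $(j,i)\prec(j',i')$ if $\deg a_j<\deg a_{j'}$, or if $j=j'$ and $i<i'$. Write $p\mapsto p^+$ for the translation $(j,i)\mapsto(j+n,i)$. For now the $u_p$ are independent variables, subject only to $u_{p^+}=tu_p$. A {\em state} is a function $f:\cP\to\Z$ with $f(p^+)=f(p)-m$. The definitions of this subsection make sense for all states with $f\ge o$.

We name the Chern roots of $V_k$ by the ties: they are $x_{p,k}$ for $p\in P_k(f)$, with $x_{p^+,k-m}=tx_{p,k}$. We also put $x_{p,o(p)-1}=u_p$, so that the roots of $V'_k$ are the $x_{p,k-1}$ with $p\in P'_k(f)$. Define
\begin{gather*}
\rho_k(p)=\#\{p'\prec p: f(p')=k\},\qquad
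\beta_k(p)=\begin{cases}\phantom{-}\#\{p'\succ p: k<o(p')\le f(p)\}&\epsilon=+,\\
-\#\{p'\prec p: k<o(p')\le f(p)\}&\epsilon=-,\end{cases}\\
\zeta_{p,k}=\frac{z_{f(p)}}{z_k}\,\h^{\rho_k(p)-\rho_{f(p)}(p)-\beta_k(p)-1}\qquad(p\in P_k(f)).
\end{gather*}
When one can take $K=0$, all $\beta_k(p)$ vanish.

\begin{definition}
Let $\Wt(f)=\Sym I_f$, where $\Sym$ is the sum over all permutations of the Chern roots of each of $V_1,\dots,V_m$, and
\begin{equation}\label{eq:I}
I_f=\prod_{k=1}^m\left[\ \prod_{p\in P_k}\frac{\te\bigl(\zeta_{p,k}\frac{x_{p,k}}{x_{p,k-1}}\bigr)}{\te(\zeta_{p,k})}\cdot
\frac{\displaystyle\prod_{\substack{p\in P'_k,\ p'\in P_k\\ p'\prec p}}\te\Bigl(\frac{x_{p',k}}{x_{p,k-1}}\Bigr)
\prod_{\substack{p\in P'_k,\ p'\in P_k\\ p\prec p'}}\te\Bigl(\frac{\h x_{p,k-1}}{x_{p',k}}\Bigr)}
{\displaystyle\prod_{\substack{p,p'\in P_k\\ p\prec p'}}\te\Bigl(\frac{x_{p,k}}{x_{p',k}}\Bigr)\,\te\Bigl(\frac{\h x_{p,k}}{x_{p',k}}\Bigr)}\right].
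\end{equation}
\end{definition}

The first product consists of the one-tie functions, and the fraction is the shuffle kernel.

Let $g$ be a state with $|P_k(g)|=|P_k(f)|$ for all $k$. We obtain $\Wt(f)|_g$ by substituting the $u_p$, $p\in P_k(g)$, for the roots of $V_k$. No denominator vanishes, since the $u_p$ are independent. A term is given by periodic bijections $b_k:P_k(g)\to P_k(f)$, with $x_{b_k(p),k}=u_p$. The first product in the numerator of the kernel shows that the term is zero unless
\begin{equation}\label{eq:mono}
p\preceq b_{o(p)}(p)\preceq b_{o(p)+1}(p)\preceq\cdots\qquad\text{for all }p.
\end{equation}
In particular $\Wt(f)|_f$ consists of one term, which is nonzero.

\subsection{The \texorpdfstring{$W$}{W} function}

We will see in \S\ref{sec:general} that the character $\mathcal M=(\cN|_g)^--\cN_\epsilon|_g$ does not depend on $g\in X^\At$. For $K=0$ it is $\cN_0^-$. Put $\cN^-=\cN_\epsilon+\mathcal M$, and
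\[
W(f)=\varepsilon_c\cdot\frac{\Wt(f)}{\te(\cN^-)},\qquad\text{where}\quad
\varepsilon_c=\prod_{j=1}^n\ \prod_{0\le i<i'<c_j}\te(\h^{i'-i})^{-1}.
\]

\subsection{\texorpdfstring{$W$}{W} functions express stable envelopes}

\begin{theorem}\label{thm:main}
Let $X$ be a bow variety of affine type A, and let $\nu$ be a generic cocharacter. Present $X$ by a diagram adapted to $\nu$. Then $W(f)$ represents $\Stab(f)$ for every fixed point $f$. That is, for every fixed point $g$ the function $\Wt(f)|_g$ is holomorphic in the $u_p$, and
\[
\Stab(f)|_g=\frac{\varepsilon_c}{\te(\cN^-|_g)}\cdot\Bigl(\Wt(f)|_g\Bigr)\Big|_{u_{j,i}=a_j\h^{-i}}.
\]
\end{theorem}

\begin{remark}
Suppose that $V_0=0$. Then $X$ is of finite type, $\DD$ is wound, $\cN=\cN_0$, and every chamber is reached with $K=0$. Renaming the variables $\h^{-k}x_{p,k}$ as $t_{-k,i}$ turns $W(f)$ into the elliptic $W$ function of \cite{BR2}. The limit procedures recalled in \cite{BR2} apply to \eqref{eq:I} factor by factor, so we only write down the elliptic flavor.
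\end{remark}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The case of a Quot scheme}

A state $g\ge o$ with the right dimensions defines a $\widetilde\Tt$-fixed point $\bar g\in\cQ$, at which $V_k$ has a basis indexed by $P_k(g)$. For $g\in X^\At$ it is the image of $g$ under $T^*\cQ\to\cQ$. The construction below is a version of the Borisov--Libgober class, as used in \cite{BL,RW1,KRW}.

\begin{proposition}\label{prop:quot}
For $f\in X^\At$ there is a $\widetilde\Tt$-equivariant class $\Psi_f$ on $T^*\cQ$ with the following properties.
\begin{enumerate}
\item It is supported on a closed invariant set $\Lambda$ whose points are bounded by $f$.
\item It is a section of $\widetilde\cL$ times a constant line bundle, and its only poles are at $\zeta_{p,k}=1$.
\item After forgetting the support, it is the pullback of a class on $\cQ$ whose restriction to $\bar g$ is $\Wt(f)|_g$.
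\end{enumerate}
\end{proposition}

\begin{proof}
Consider complete flags in $V_1,\dots,V_m$. We index them as decreasing filtrations $V_k^{\succeq p}$ that jump at $p\in P_k(f)$, with quotient lines $x_{p,k}$. Filter $F$ by its ordered basis. Let $Z$ be the space of points of $\cQ$ together with flags preserved by all $C_k$. The map $Z\to\cQ$ is proper.

The space $Z$ is the quotient of an open subset of a vector space of triangular matrices by a free action of a Borel subgroup. So it is smooth, and
\begin{equation}\label{eq:TZ}
T\cQ-TZ=\sum_{k=1}^m\Bigl(\sum_{p'\prec p}\frac{x_{p',k}}{x_{p,k-1}}-\sum_{p\prec p'}\frac{x_{p,k}}{x_{p',k}}\Bigr),
\end{equation}
with the ranges of \eqref{eq:I}. The diagonal entries $x_{p,k-1}\to x_{p,k}$ of the $C_k$ cut out a normal crossing divisor. Let $\Omega$ be the bundle of one-forms with logarithmic poles along it. In $\Omega^\vee$ the diagonal entries give trivial lines, which cancel the Cartan subalgebra. Hence
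\[
\Omega^\vee=\sum_{k=1}^m\Bigl(\sum_{p\prec p'}\frac{x_{p',k}}{x_{p,k-1}}-\sum_{p\prec p'}\frac{x_{p',k}}{x_{p,k}}\Bigr).
\]
Let $\Psi_f$ be the pushforward along $Z\times_\cQ T^*\cQ\to T^*\cQ$ of
\begin{equation}\label{eq:integrand}
\te(\h\Omega)\prod_{k=1}^m\prod_{p\in P_k}\frac{\te(\zeta_{p,k}x_{p,k}/x_{p,k-1})}{\te(\zeta_{p,k})}.
\end{equation}

(1) Pulling back covectors gives a section of $\h\Omega$ on $Z\times_\cQ T^*\cQ$. Let $\Lambda$ be the image of its zero locus. At a zero, $(D_k)$ is trace-orthogonal to all strictly triangular variations of $(C_k)$. So the $D_k$ preserve the flags as well. Coarsening the flags by degree shows that the point is bounded by $f$.

(2) The product of \eqref{eq:integrand} and the Euler class of \eqref{eq:TZ} is $I_f$. So we must check that $I_f$ and $\widetilde\cL$ have the same quadratic form, up to terms without $x$ variables. Up to such terms, the form of $I_f$ is that of $\Theta(T\cQ)$ plus
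\[
-2\h\,c_1(\Omega^\vee)+2\sum\zeta_{p,k}(x_{p,k}-x_{p,k-1}).
\]
Use $P'_k=P_k\sqcup f^{-1}(k)$ and $P_k\sqcup o^{-1}(k+1)=P_{k+1}\sqcup f^{-1}(k+1)$. They show that the coefficient of $x_{p,k}$ in $c_1(\Omega^\vee)$ is
\[
\mu_{p,k}=\rho_k(p)+r_{k+1}-\rho_{k+1}(p)-[f(p)=k+1]-\#\{p'\succ p:o(p')=k+1\}.
\]
Here $[\ \cdot\ ]$ is $1$ if the condition holds and $0$ otherwise. With the convention $\zeta_{p,f(p)}=1$, the definition of $\zeta$ gives $\zeta_{p,k}/\zeta_{p,k+1}=\tilde\kappa_k\h^{\mu_{p,k}}$. This is the required identity. Note that this computation applies to every state $f\ge o$.

(3) The class \eqref{eq:integrand} is pulled back from $Z$. The fixed points of $Z$ over $\bar g$ are the families of bijections satisfying \eqref{eq:mono}. By the localization formula, each contributes the corresponding value of $I_f$.
\end{proof}

In particular $\Wt(f)|_g$ is holomorphic in the $u_p$.

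\subsection{The general case}\label{sec:general}

We now restrict from $\widetilde\Tt$ to $\Tt$, that is, we put $u_{j,i}=a_j\h^{-i}$.

\begin{lemma}\label{lem:split}
There is a $\Tt$-invariant open set $U\subset T^*\cQ$ containing $X^\At$, and a direct summand $\cN^-$ of $\cN|_U$, such that:
\begin{enumerate}
\item $\cN^--\cN_\epsilon$ is constant, and $\cN^-|_g=(\cN|_g)^-$ for all $g\in X^\At$;
\item the component $\mathsf s^-$ of $\mathsf s$ in $\cN^-$ vanishes on $\Lambda\cap U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a weight $\xi$ {\em deep} if $\epsilon\deg\xi>\epsilon\deg a_j$ for $1\le j\le n$, and {\em shallow} otherwise. By the choice of $K$, the weight $a_jt^l$ is deep for $1\le j\le n$ and $l>K$.

We first split off the shallow weights of $V_0$. Let $H$ be the trivial bundle with a basis vector of weight $u_{j,i}t^l$ for each $1\le j\le n$, $1\le l\le K$ and $0\le i<c_j-ml$. Using $V_0=t^lV_{ml}$, define equivariant maps $\iota:H\to V_0$ and $\pi:V_0\to H$ on $\Xt$. The map $\iota$ sends the basis vector $(j,i,l)$ to $C_{ml}\cdots C_1e_{j,i}$. The $(j,i,l)$-coordinate of $\pi(v)$ is the coefficient of $e_{j,i+ml}$ in $D_1\cdots D_{ml}v$. In the middle of these compositions we only use the components between the spaces $V_k$.

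By \eqref{eq:DC}, we have $\pi\iota=1$ at each $g\in X^\At$. On the open set where the invariant function $\Delta=\det(\pi\iota)$ is nonzero, $V_0=H\oplus\ker\pi$. By Lemma~\ref{lem:fixed}, all weights of $\ker\pi|_g$ are deep. So the number $h$ of shallow weights of $V_0|_g$ is that of $H$, independently of $g$.

On $\{\Delta\ne0\}$ the bundle $\cN$ is the direct sum of $\h\Hom(\ker\pi,F')$, $\Hom(F',\ker\pi)$ and a trivial bundle. Let $\cN^-$ be the negative part of the trivial bundle, plus the first summand if $\epsilon=+$ or the second if $\epsilon=-$. At any $\nu$-fixed point where $\ker\pi$ has only deep weights, this is exactly the negative part of $\cN$. This proves (1).

Let $U$ be the subset of $T^*\cQ$ where $\Delta\neq0$. If $\epsilon=+$, we also require that $\cG^{>\delta}V_0$ has codimension at most $h$, where $\delta=\max_{1\le j\le n}\deg a_j$. This condition is open and invariant, and it holds on $X^\At$.

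Let $y\in\Lambda\cap U$, and let $y_0\in\Xt$ be its limit, as in Lemma~\ref{lem:bounded}. Then $V_0|_{y_0}$ has at most $h$ shallow weights. For $\epsilon=+$ this is the condition just imposed. For $\epsilon=-$ it follows from $\cG^{\ge\delta}V_0\subset V_0^{\ge\delta}$, with $\delta=\min_{1\le j\le n}\deg a_j$. On the other hand $\Delta(y_0)=\Delta(y)\ne0$, so $H$ accounts for $h$ shallow weights at $y_0$. Hence $\ker\pi|_{y_0}$ has only deep weights, and $\cN^-|_{y_0}$ has only negative weights. An invariant section of such a bundle vanishes on every orbit attracted to $y_0$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:transv}, the section $\mathsf s^-$ is transverse to zero along $X\cap U$. Remove from $U$ the closed set where it vanishes nontransversally. Then $Y=\{\mathsf s^-=0\}$ is smooth, with normal bundle $\cN^-$. It contains both $X\cap U$ and $\Lambda\cap U$. By the Thom isomorphism, $\Psi_f|_U$ is the pushforward of a class $\Phi$ on $Y$ supported on $\Lambda\cap U$. Therefore
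\begin{equation}\label{eq:Phi}
\te(\cN^-|_g)\cdot\Phi|_g=\Wt(f)|_g\qquad(g\in X^\At).
\end{equation}

By Lemma~\ref{lem:bounded}, the restriction of $\Phi$ to $X\cap U$ is supported on $X_{\le f}$, which is closed in $X$. This set lies in $U$, because an invariant open set containing $g$ contains $\Att(g)$. So the restriction extends by zero to $X$. By \eqref{eq:LL}, it is a section of $\cL$ times a constant line bundle. Its poles only involve $z,\tau,\h$.

It remains to compute $\Phi|_f$. Write $T_{\bar f}\cQ=T^\prec+T^\succ$, where the two summands collect the weights $u_{p'}/u_p$ with $p'\prec p$ and with $p'\succ p$. The only term of $\Wt(f)|_f$ is $\te\bigl(T^\prec+\h(T^\succ)^\vee\bigr)$. The $\At$-fixed part $T^0$ of $T_{\bar f}\cQ$ is the tangent space of the product of the complete flag varieties of the $F_j$. Its weights are $u_{j,i}/u_{j,i'}=\h^{i'-i}$ for $i<i'$. So $T^0\subset T^\prec$ and $\te(T^0)=\varepsilon_c^{-1}$. Consequently
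\[
T^\prec+\h(T^\succ)^\vee=T^0+T^-_f\Xt=T^0+T^-_fX+\cN^-|_f,
\]
and $\varepsilon_c\Phi|_f=\te(T^-_fX)$. This also identifies the constant line bundle of $\varepsilon_c\Phi$ as $\cL_f^{-1}$. Thus $\varepsilon_c\Phi$ satisfies Definition~\ref{def:stab}, and \eqref{eq:Phi} is the asserted formula.
\end{proof}

\section{Application: 3d mirror symmetry}\label{sec:mirror}

\subsection{The mirror identity}

The mirror diagram $\DD^!$ is obtained by exchanging the two kinds of fivebranes. To keep our numbering, we read the circle in the opposite direction, so that $\Ab^!_k=\Zb_k$ and $\Zb^!_j=\Ab_j$. The reversal does not change the variety, since the normal form at a D5 brane is the same on whichever side the larger space lies \cite[\S3]{NT}. It turns the left-to-right chamber into $\mathfrak C_-$.

We have $c^!=r$ and $r^!=c$. Winding commutes with taking the mirror, so we may assume that $\DD$ and $\DD^!$ are both wound and that $N\ge2$. Then $\One_{kj}\mapsto\One_{jk}$ gives a bijection $f\mapsto f^!$ between the fixed points of $X$ and of $X^!=X(\DD^!)$. Let $\#f$ be the number of pairs of ties $\One_{kj},\One_{k'j'}$ of $f$ with $k<k'$ and $j<j'$, counted up to translation.

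\begin{theorem}\label{thm:mirror}
Use the chamber $\mathfrak C_+$ on $X$ and the chamber $\mathfrak C_-$ on $X^!$. Identify the variables by
\begin{equation}\label{eq:swap}
a^!_k=z_k\h^{1-r_k},\qquad t^!=\tau,\qquad z^!_j=a_j^{-1},\qquad\tau^!=t^{-1},\qquad\h^!=\h^{-1}.
\end{equation}
Then for all fixed points $f,g$ of $X$,
\[
\frac{\Stab(f)|_g}{\Stab(g)|_g}=(-1)^{\#f+\#g}\,\frac{\Stab(g^!)|_{f^!}}{\Stab(f^!)|_{f^!}}.
\]
\end{theorem}

The proof takes up \S\S\ref{sec:exchange}--\ref{sec:states}. We will use the functions
\[
\phi(x,y)=\frac{\te(\h)\te(x/y)}{\te(x)\te(y)},\qquad
\psi(x)=\frac{\te(\h/x)}{\te(x)},\qquad \chi(x)=\psi(x)\psi(1/x).
\]
They satisfy
\begin{gather}
\phi(y,x)=\phi(1/x,1/y)=-\phi(x,y),\qquad\phi(x,\h^{-1})=\psi(1/x),\qquad\chi(\h^{-1})=0,\label{eq:easy}\\
\chi(x)-\chi(y)=\phi(x,y)\,\phi(1/x,y).\label{eq:fay}
\end{gather}
The last identity is a case of the trisecant identity. It follows from the classical fact that $\te(xy)\te(x/y)/(\te(x)\te(y))^2$ is a constant multiple of $\wp(y)-\wp(x)$.

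\subsection{The exchange relation}\label{sec:exchange}

For $k,l\ge1$, let $\Wt_{kl}(u_1,u_2)$ be the nonperiodic $\Wt$ function of two ties $1\prec2$ with $o=1$ and with ends $k$ and $l$. That is, in \eqref{eq:I} we take $\cP=\{1,2\}$ and $\beta=0$, and we multiply over all levels. The next lemma is the R-matrix relation of \cite{RTV}. We prove it in our conventions.

\begin{lemma}\label{lem:two}
The function $\Wt_{kk}$ is symmetric in $u_1,u_2$. For $k<l$,
\[
\Wt_{kl}(u_1,u_2)=\phi\Bigl(\frac{u_2}{u_1},\frac{z_l}{z_k}\Bigr)\Wt_{lk}(u_1,u_2)+\psi\Bigl(\frac{u_2}{u_1}\Bigr)\Wt_{lk}(u_2,u_1).
\]
\end{lemma}

\begin{proof}
We use induction on $k$. Recall that the product of the two zeros of a nonzero theta function of order two is prescribed by its multiplier.

We have $\Wt_{11}=1$. Let $k=1<l$ and $y=z_l/z_1$, and let $x$ be the variable of level one. Up to a common factor,
\[
\Wt_{1l}=\te(\h u_1/x)\frac{\te(yx/u_2)}{\te(y)},\qquad
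\Wt_{l1}=\te(x/u_2)\frac{\te(yx/(\h u_1))}{\te(y/\h)}.
\]
In $x$, all three terms of the identity have order two, and their zeros have product $\h u_1u_2/y$. The identity holds at $x=u_1$ and at $x=u_2$, so it holds everywhere.

Let $k\ge2$, and let $x_1,x_2$ be the variables of level one. Then $\Wt_{kl}(u_1,u_2)$ is the symmetrization in $x_1,x_2$ of
\[
\frac{\te(x_1/u_2)\,\te(\h u_1/x_2)}{\te(x_1/x_2)\,\te(\h x_1/x_2)}\cdot
\frac{\te(\zeta_{1,1}x_1/u_1)\,\te(\zeta_{2,1}x_2/u_2)}{\te(\zeta_{1,1})\,\te(\zeta_{2,1})}\cdot\Wt'_{kl}(x_1,x_2),
\]
where $\Wt'$ is the two-tie function of the levels $\ge2$. The same holds for $\Wt_{lk}$. The $u$-dependent part of the quadratic form is symmetric in $u_1,u_2$ if $k=l$. If $k\ne l$, it is $-2u_1(z_k-\h)-2u_2z_l$ plus a symmetric expression independent of $k,l$. So the terms of each identity have the same multipliers in $u_1$ and $u_2$.

Let $G(u_1,u_2)$ be the difference of the two sides. The poles at $u_1=u_2$ cancel. So $G$ is a theta function of order two in each $u_i$, and the prescribed product of its zeros depends on $z$. By induction $G(x_1,x_2)=0$. If $k=l$, then $G(x_2,x_2)=0$ trivially. If $k<l$, then $G(x_2/\h,x_2)=0$ term by term, because $\psi(\h)=0$. Hence $G(u_1,x_2)=0$ for all $u_1$. By symmetry in $x_1,x_2$ we also have $G(u_1,x_1)=0$, and so $G=0$.
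\end{proof}

In the chamber $\mathfrak C_\epsilon$ we identify the ordered set $\cP$ with $\Z$. Then $u_{p+N}=t^\epsilon u_p$, and a state is a function $f:\Z\to\Z$ with $f(p+N)=f(p)-\epsilon m$. The function $o$ is determined by the {\em window} $o^{-1}(1)$, a set of $N$ consecutive integers. We again treat the $u_p$ as independent, and we allow any window.

Let $s=s_p$ exchange $p+iN$ and $p+1+iN$ for all $i\in\Z$. It acts on states by $f\mapsto fs$, and on functions by permuting the $u$ variables. Every state can be sorted by the $s_p$ into a monotone state. The numbers $\sum_p([f(p)>k]-[o(p)>k])$ are constant on orbits, and they determine a monotone state. They equal $|P_k(f)|$ when $f\ge o$. Hence each orbit contains exactly one monotone state $f_0$, and all fixed points of $X$ lie in one orbit.

For $f,g$ in one orbit, choose a window with $f,g\ge o$ and put
\[
M^\epsilon_{f,g}=\Wt(f)|_g\big/\Wt(g)|_g.
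\]
By Theorem~\ref{thm:main}, for fixed points of $X$ we have
\begin{equation}\label{eq:ratio}
\Stab(f)|_g\big/\Stab(g)|_g=M^\epsilon_{f,g}\big|_{u_{j,i}=a_j\h^{-i}}.
\end{equation}
Write $M_f$ for the row $(M_{f,g})_g$, and set $z_f(p)=z_{f(p)}\h^{-\rho_{f(p)}(p)}$. For $s=s_p$ and $x=u_{p+1}/u_p$, define an involution $\tilde s$ on rows by
\[
(\tilde sR)_g=\gamma_g\,s(R_{gs}),\qquad
\gamma_g=\begin{cases}\psi(x)^{-1}&g(p)<g(p+1),\\ 1&g(p)=g(p+1),\\ \psi(1/x)&g(p)>g(p+1).\end{cases}
\]

\begin{proposition}\label{prop:rec}
The matrix $M=M^\epsilon$ does not depend on the window. It is the unique matrix on the orbit that satisfies, for all $p$,
\begin{align}
M_{fs}&=\phi\bigl(x,z_f(p)/z_f(p+1)\bigr)M_f+\psi(x)\,\tilde sM_f&&\text{if }f(p)>f(p+1),\label{eq:L1}\\
M_f&=\tilde sM_f&&\text{if }f(p)=f(p+1),\label{eq:L2}
\end{align}
together with the initial condition $M^+_{f_0,g}=\delta_{f_0,g}$, respectively $M^-_{f,f_0}=\delta_{f,f_0}$.
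\end{proposition}

\begin{proof}
Moving the window one step in the direction $-\epsilon$ lowers $o(p)$ from $1$ to $1-m$ for one $p$, and likewise for its translates. For $1-m\le k\le0$, this $p$ becomes the smallest ($\epsilon=+$) or the largest ($\epsilon=-$) element of $P'_k(f)$ and of $P'_k(g)$. By \eqref{eq:mono}, $x_{p,k}=u_p$ in every nonzero term. The new one-tie factors are then $1$, and the new kernel factors are symmetric in the other roots of $V_k$ and of $V'_k$. So $\Wt(f)|_g$ is multiplied by a nonzero factor that only depends on $g$, and $M$ does not change.

Now choose a window with $o(p)=o(p+1)$. The factors of $I_f$ that only involve the two ties $p,p+1$, or a common translate of them, form the two-tie product with $z_k$ replaced by $z_k\h^{-\rho_k(p)}$. The other factors are symmetric in the variables of these two ties at every level, including $u_p,u_{p+1}$, and they are the same for $f$ and $fs$. By Lemma~\ref{lem:two}, $\Wt(f)$ is $s$-invariant if $f(p)=f(p+1)$. If $f(p)>f(p+1)$, then
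\[
\Wt(fs)|_g=\phi\bigl(x,z_f(p)/z_f(p+1)\bigr)\,\Wt(f)|_g+\psi(x)\,s\bigl(\Wt(f)|_{gs}\bigr).
\]
Take $g=fs$, where $\Wt(f)|_{fs}=0$ by \eqref{eq:mono}. We find that $s(\Wt(gs)|_{gs})=\gamma_g\Wt(g)|_g$ when $g(p)<g(p+1)$. Applying $s$ gives the same relation when $g(p)>g(p+1)$, and it is clear in the case of equality. This proves \eqref{eq:L1} and \eqref{eq:L2}.

The set $P_k(f_0)$ consists of the smallest ($\epsilon=+$) or the largest ($\epsilon=-$) elements of $\{p:o(p)\le k\}$. So the initial conditions follow from \eqref{eq:mono}.

For $\epsilon=+$, relation \eqref{eq:L1} determines all rows from the row $f_0$. For $\epsilon=-$, suppose that a column $g$ with $g(p)<g(p+1)$ is known. The $g$-entries of \eqref{eq:L1} and \eqref{eq:L2} give $M_{f,gs}$ for $f(p)\ge f(p+1)$. The $gs$-entry of \eqref{eq:L1} then gives $M_{fs,gs}$. Every column is reached from $f_0$ in this way.
\end{proof}

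\subsection{Bijective states}

Suppose that $m=N$, and consider states $w,v$ that are bijections $\Z\to\Z$. Here \eqref{eq:L2} is empty, and \eqref{eq:L1} reads
\begin{equation}\label{eq:L}
M_{ws,v}=\phi(x,z_{w(p)}/z_{w(p+1)})\,M_{w,v}+\chi(x)^{[v(p)>v(p+1)]}\,s(M_{w,vs})
\end{equation}
for $w(p)>w(p+1)$. By the last paragraph of the previous proof, the entries of $M^\pm$ are polynomials in the functions $\phi(u_p/u_{p'},z_k/z_{k'})$ and $\chi(u_p/u_{p'})$, with $p\ne p'$ and $k\ne k'$. So they are regular under any specialization that keeps the $u_p$ distinct and the $z_k$ distinct.

Let $\sigma=\sigma_k$ exchange $k+iN$ and $k+1+iN$ for all $i$. It acts by $w\mapsto\sigma w$ and by permuting the $z$ variables. Say that $w$ is {\em upper} if $w^{-1}(k)<w^{-1}(k+1)$. For a bijective state $w$ of sign $+$, let $\ell(w)$ be the number of pairs $p<p'$ with $w(p)<w(p')$, up to translation. Let $w^!$ be the bijective state of sign $-$ given by $w^!(-k)=w^{-1}(k)$.

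\begin{proposition}\label{prop:full}
Under the substitution $u^!_{-k}=z_k$, $z^!_p=u_p^{-1}$, $\h^!=\h^{-1}$ we have
\[
M^+_{w,v}=(-1)^{\ell(w)+\ell(v)}M^-_{v^!,w^!}.
\]
Moreover, let $v$ be upper, and put $x=u_{v^{-1}(k+1)}/u_{v^{-1}(k)}$ and $y=z_{k+1}/z_k$. Then both $M^+$ and $M^-$ satisfy
\begin{equation}\label{eq:R}
M_{w,\sigma v}=\phi(x,y)\,M_{w,v}+\chi(y)^{[w\text{ is upper}]}\,\sigma(M_{\sigma w,v}).
\end{equation}
\end{proposition}

\begin{proof}
We first prove \eqref{eq:R} for $M=M^+$. Let $\Pi_v=\prod\psi(u_{p'}/u_p)$, with the product over the pairs counted by $\ell(v)$. Form the finite formal sum $E_w=\sum_vM_{w,v}\Pi_v\langle v\rangle$, and let $s$ act by $s(c\langle v\rangle)=s(c)\langle vs\rangle$. Since $s(\Pi_{vs})=\gamma_v\Pi_v$, relation \eqref{eq:L1} becomes
\begin{equation}\label{eq:E}
E_{ws}=\Bigl(\phi\bigl(u_{p+1}/u_p,\,z_{w(p)}/z_{w(p+1)}\bigr)+\psi(u_{p+1}/u_p)\,s\Bigr)E_w\qquad\text{if }\ell(ws)>\ell(w).
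\end{equation}
Put $x_v=u_{v^{-1}(k)}/u_{v^{-1}(k+1)}$, and define an additive operator by
\[
\mathsf R(c\langle v\rangle)=\sigma(c)\bigl(\phi(x_v,y)\langle v\rangle+\psi(x_v)\langle\sigma v\rangle\bigr).
\]
It commutes with each $s$, because $s(x_v)=x_{vs}$.

We claim that $E_{\sigma w}=\mathsf RE_w$ whenever $\ell(\sigma w)>\ell(w)$. If $\ell(w)=0$, then $\sigma w=ws_p$ for $p=w^{-1}(k+1)$, and the claim is \eqref{eq:E}. Otherwise write $w=w's$ with $\ell(w')<\ell(w)$. Then $\ell(w')<\ell(\sigma w')<\ell(\sigma w's)$. Apply $\mathsf R$ to \eqref{eq:E} for $w'$. By induction, the result is the right side of \eqref{eq:E} for $\sigma w'$. This proves the claim.

Now let $w$ and $v$ both be upper. Then $x_{\sigma v}=x=1/x_v$ and $\Pi_v=\psi(x)\Pi_{\sigma v}$. The coefficients of $\langle\sigma v\rangle$ and $\langle v\rangle$ in $E_w=\mathsf RE_{\sigma w}$ give
\begin{align*}
M_{w,\sigma v}&=\phi(x,y)\,\sigma(M_{\sigma w,\sigma v})+\chi(x)\,\sigma(M_{\sigma w,v}),\\
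M_{w,v}&=\sigma(M_{\sigma w,\sigma v})+\phi(1/x,y)\,\sigma(M_{\sigma w,v}).
\end{align*}
Subtract $\phi(x,y)$ times the second equation from the first and use \eqref{eq:fay}. This gives \eqref{eq:R} for the row $w$. Apply $\sigma$ to the second equation and use \eqref{eq:easy}. This gives \eqref{eq:R} for the row $\sigma w$.

Define $M'_{v^!,w^!}=(-1)^{\ell(w)+\ell(v)}M^+_{w,v}$. We have $(\sigma_kv)^!=v^!s_{-k-1}$, and $v$ is upper exactly when $v^!(-k-1)>v^!(-k)$. Inverting $\h$ preserves $\chi$, and it turns $\phi(1/y,1/x)$ into $-\phi(x,y)$. Therefore \eqref{eq:R} for $M^+$ is \eqref{eq:L} for $M'$. The initial conditions correspond as well, so $M'=M^-$ by Proposition~\ref{prop:rec}. In the same way, \eqref{eq:L} for $M^+$ is \eqref{eq:R} for $M'$.
\end{proof}

\subsection{General states}\label{sec:states}

Fix any orbit of states, of either sign, with $r_k=|f^{-1}(k)|$. Enumerate by $\Z$, in lexicographic order, the pairs $(k,i)$ with $k\in\Z$ and $0\le i<r_k$. The {\em standardization} of $f$ is the bijective state
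\[
\hat f(p)=\bigl(f(p),\rho_{f(p)}(p)\bigr).
\]

\begin{proposition}\label{prop:std}
We have $M^\epsilon_{f,g}=M^\epsilon_{\hat f,\hat g}$ after the specialization $z_{(k,i)}=z_k\h^{-i}$.
\end{proposition}

\begin{proof}
We check that the right side satisfies the conditions of Proposition~\ref{prop:rec}. All entries below are specialized. Note that $z_{\hat f(p)}$ becomes $z_f(p)$, and that $\widehat{fs}=\hat fs$ if $f(p)\ne f(p+1)$.

First we show that
\begin{equation}\label{eq:compat}
(\tilde sM_{\hat f})_{\hat g}=\gamma_g\,s\bigl(M_{\hat f,\widehat{gs}}\bigr).
\end{equation}
This is clear if $g(p)\ne g(p+1)$. If $g(p)=g(p+1)$, then $\hat gs=\sigma\hat g$, where $\sigma$ exchanges some $(k,i)$ with $(k,i+1)$. Every standardization is upper for this $\sigma$, and $y=\h^{-1}$. So \eqref{eq:R} and \eqref{eq:easy} give $M_{\hat f,\hat gs}=\psi(1/x)M_{\hat f,\hat g}$. Since $\gamma_{\hat g}=\psi(x)^{-1}$, this proves \eqref{eq:compat}.

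Relation \eqref{eq:L1} follows from \eqref{eq:compat}. If $f(p)=f(p+1)$, apply \eqref{eq:L1} to the bijective state $\hat fs$. It gives
\[
M_{\hat f}=\psi(1/x)M_{\hat fs}+\psi(x)\,\tilde sM_{\hat fs}=(1+\tilde s)\bigl(\psi(1/x)M_{\hat fs}\bigr).
\]
This row is $\tilde s$-invariant, so \eqref{eq:L2} follows too.

For $\epsilon=-$ the state $\hat f_0$ is monotone, which gives the initial condition. For $\epsilon=+$, the state $\hat f_0$ is reached from the monotone bijection by the $s_p$ with $f_0(p)=f_0(p+1)$. By \eqref{eq:L}, its row is supported on its orbit under these $s_p$. The only standardization in that orbit is $\hat f_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mirror}]
The bijection $\hat f$ compares two orders on the ties $\One_{kj}$ of $f$. Its source is ordered by increasing $j$ and then decreasing $k$. Its target is ordered by increasing $k$ and then increasing $j$. For the fixed point $f^!$ in the chamber $\mathfrak C_-$, the source is ordered by decreasing $k$ and then decreasing $j$, and the target by increasing $j$ and then decreasing $k$. So, with suitable origins for the enumerations, the standardization of $f^!$ is $(\hat f)^!$.

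By \eqref{eq:ratio} and Proposition~\ref{prop:std}, the left side of the theorem is $M^+_{\hat f,\hat g}$ at $u_{j,i}=a_j\h^{-i}$ and $z_{(k,i)}=z_k\h^{-i}$. Under the substitution of Proposition~\ref{prop:full}, these values become
\[
u^!_{k,i}=z_{(k,r_k-1-i)}=a^!_k(\h^!)^{-i},\qquad z^!_{(j,i)}=u_{j,i}^{-1}=z^!_j(\h^!)^{-i},
\]
with the variables \eqref{eq:swap}. At these values $M^-_{\hat g^!,\hat f^!}$ is the ratio on the right side of the theorem. Finally, $\ell(\hat f)=\#f+\sum_{k=1}^m\binom{r_k}2$. The theorem follows from Proposition~\ref{prop:full}.
\end{proof}

\subsection{The duality interface}

Through \eqref{eq:swap}, the torus with coordinates $a,t,z,\tau,\h$ acts on $X\times X^!$.

\begin{theorem}\label{thm:interface}
There is a holomorphic elliptic class $\mathfrak m$ on $X\times X^!$ such that for all fixed points $f,g$,
\[
\mathfrak m|_{X\times f^!}=(-1)^{\#f}\,\te(T^-_{f^!}X^!)\Stab(f),\qquad
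\mathfrak m|_{g\times X^!}=(-1)^{\#g}\,\te(T^-_gX)\Stab(g^!).
\]
\end{theorem}

\begin{proof}
We first show that the line bundle $\mathcal K=\cL_f\otimes\cL^!_{f^!}$ does not depend on $f$. For a state $g$, let $\omega_g$ be the quadratic form of $\widetilde\cL|_{\bar g}$ minus that of $\Wt(g)|_g$. By the computation in Proposition~\ref{prop:quot}(2), a nonzero entry $M_{f,g}$ has the form $\omega_g-\omega_f$. If $f(p)>f(p+1)$, then $M_{fs,f}\neq0$ by \eqref{eq:L1}, and these entries connect the orbit. So $M$ determines all the differences $\omega_g-\omega_f$. By Propositions~\ref{prop:std} and~\ref{prop:full}, these differences are preserved by standardization and negated by $w\mapsto w^!$. For $g\in X^\At$, \S\ref{sec:general} shows that $\omega_g$ specializes to the form of $\cL_g$, up to a term independent of $g$. The claim follows.

By Theorem~\ref{thm:mirror}, the two prescriptions for $\mathfrak m$ agree at every fixed point $(g,f^!)$. So they define a meromorphic section $\mathfrak m$ of the vector bundle $\cH\otimes\cH^!\otimes\mathcal K^{-1}$ on $\Base$. Call an irreducible divisor a {\em $z$-divisor} if it is pulled back from the variables $z,\tau,\h$ but not from $\h$ alone. Define {\em $a$-divisors} in the same way with $a,t,\h$. No divisor is of both kinds.

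Restriction of $\cH^!$ to the fixed points of $X^!$ is an isomorphism away from the zeros of the $\te(T^-_{f^!}X^!)$, which are $z$-divisors. By Lemma~\ref{lem:unique}, the poles of $\Stab(f)$ are $z$-divisors too. So the first prescription shows that every pole of $\mathfrak m$ is a $z$-divisor. The second shows that every pole is an $a$-divisor. Hence $\mathfrak m$ has no poles, and it is holomorphic because $\Base$ is smooth. The exterior product maps it to the required class.
\end{proof}

\subsection{The Hilbert scheme}

Let $X=\Hilb^d(\C^2)$, and let $t_1,t_2$ be the weights of $\C^2$, with $t_1t_2=\h$. Let $\cV$ be the tautological bundle, with $\cV|_\lambda=\sum_i\sum_{l=1}^{\lambda_i}t_1^{1-l}t_2^{1-i}$. Use the line bundle $\Theta(T^{1/2})\otimes\cU(\cV,z)$, where $T^{1/2}=\cV+(t_1-1)\End\cV$ is the usual polarization, and the chamber in which $t_1$ is repelling. Put
\[
T_{\lambda\mu}(t_1,z,\h)=\Stab(\lambda)|_\mu\big/\Stab(\mu)|_\mu.
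\]

\begin{corollary}\label{cor:hilb}
For all partitions $\lambda,\mu$ of $d$, with transposes $\lambda',\mu'$,
\[
T_{\lambda\mu}(t_1,z,\h)=T_{\mu'\lambda'}(z,t_1,\h^{-1}).
\]
\end{corollary}

\begin{proof}
The variety $X$ is the bow variety with $m=n=1$ and both dimensions equal to $d$, where $t_1=t^{-1}$ and $t_2=\h t$. Put $a_1=1$ and wind $N\ge\max(d,2)$ times. By \eqref{eq:HW},
\[
V_1=t^{N-1}\cV+P,\qquad P=\sum_{i,l\ge0,\ i+l\le N-2}\h^{-i}t^l.
\]
This diagram is wound, and it is its own mirror. The partition $\lambda$ is the tie diagram $f(1,i)=\lambda_{i+1}+N-i$, and $f^!=f$. The number $\#f=\sum_{i<i'}(f(1,i)-f(1,i')-1)$ has the same parity for all $\lambda$.

Substituting for $V_1$ gives
\[
\alpha=T^{1/2}+R\,\cV^\vee-\h R^\vee\cV+\text{constant},\qquad R=t^{1-N}(t^{-1}-1)P.
\]
Since $R$ has rank zero, $\Theta(\alpha)$ and $\Theta(T^{1/2})$ differ by a constant. So $z=\kappa_1$, which is $\tau/\h$ in $\mathfrak C_+$ and $\tau$ in $\mathfrak C_-$. The substitution \eqref{eq:swap} therefore reads $t_2^!=z$ and $z^!=t_1$. Finally, exchange the two coordinates of $\C^2$ on $X^!$. This transposes the partitions and exchanges the two chambers, and it preserves $\cV$ and, up to a constant, $\Theta(T^{1/2})$. Now apply Theorem~\ref{thm:mirror}.
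\end{proof}

\begin{example}
Let $d=N=2$. The partitions $(1,1)$ and $(2)$ are the states $f_0=(3,2)$ and $f_0s_1s_0=(4,1)$. Two applications of \eqref{eq:L1} give
\[
T_{(2),(1,1)}=\frac{\te(\h)}{\te(\h/t_1)\,\te(z)}\left(\frac{\te(t_1)\,\te(t_1^2z/\h)}{\te(t_1^2/\h)}-\frac{\te(\h z)\,\te(t_1z^2)}{\te(\h z^2)}\right).
\]
Corollary~\ref{cor:hilb} says that this is invariant under $t_1\leftrightarrow z$, $\h\mapsto\h^{-1}$, which is a four-term theta function identity.
\end{example}

\end{document}
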